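\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\renewcommand{\mod}{\opname{mod}}
\newcommand{\per}{\opname{per}}
\newcommand{\pvd}{\opname{pvd}}
\newcommand{\add}{\opname{add}}
\newcommand{\sg}{\opname{sg}}
\newcommand{\rad}{\opname{rad}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\sHom}{\underline{\opname{Hom}}}
\newcommand{\RHom}{\opname{RHom}}
\newcommand{\End}{\opname{End}}
\newcommand{\Aut}{\opname{Aut}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\Tor}{\opname{Tor}}
\newcommand{\tr}{\opname{tr}}
\newcommand{\op}{^{op}}
\newcommand{\ten}{\otimes}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cd}{{\mathcal D}}

\begin{document}

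\title[Recognizing Calabi-Yau tilted algebras]{Recognizing Calabi-Yau tilted
algebras\\ from their singularity categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keller and Reiten showed that $2$-Calabi-Yau tilted algebras are Gorenstein of
dimension at most one and stably $3$-Calabi-Yau. Over an algebraically closed
field of characteristic zero, we prove the converse when both Calabi-Yau
conditions are imposed at the dg level. We deduce an intrinsic characterization
of finite-dimensional Jacobian algebras. In any characteristic, and with no
Calabi-Yau hypothesis, we classify the dg enhanced triangulated categories with
a cluster tilting object by a Gorenstein algebra, a bimodule and one extension
class. The selfinjective case is a theorem of Jasso and Muro. The converse and
the classification extend to $d$-cluster tilting objects whose first $t$
negative selfextension groups vanish, provided that $d\leq 2t+2$. We show that
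this bound is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and $T$ a cluster tilting object in a
$\Hom$-finite $2$-Calabi-Yau triangulated category. The algebra $A=\End(T)$ is
called $2$-Calabi-Yau tilted. Cluster-tilted algebras are of this form, and so
are all finite-dimensional Jacobian algebras \cite{Amiot}. The main theorem of
Keller and Reiten \cite{KR} says that $A$ is Gorenstein of dimension at most $1$
and that its singularity category, that is, the stable category of its
Cohen-Macaulay modules, is $3$-Calabi-Yau.

Garc\'ia Elsener \cite{GE} asked whether these two properties characterize the
$2$-Calabi-Yau tilted algebras, and showed that they do among monomial algebras.
Amiot and Oppermann \cite{AO} recognized higher preprojective algebras among
graded algebras by a graded bimodule form of the two properties and a vanishing
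condition. Jasso and Muro \cite{JM,JM2} classified the algebraic categories for
which $A$ is selfinjective. For general $A$, the category has been reconstructed
from a dg algebra with zeroth homology $A$ by Keller--Liu \cite{KL}, Hanihara
\cite{Hanihara} and Tomonaga \cite{Tomonaga}. The conditions in these last
results concern the dg algebra or the category, rather than $A$ itself.

We will prove the converse for all algebras, with the Calabi-Yau conditions read
at the dg level. If $k$ has characteristic zero, we find that the following are
equivalent for a basic finite-dimensional algebra $A$:
\begin{itemize}
\item[(1)] $A$ is the endomorphism algebra of a cluster tilting object in a dg
category with a right $2$-Calabi-Yau structure;
\item[(2)] $A$ is Gorenstein of dimension at most $1$ and its dg singularity
category has a right $3$-Calabi-Yau structure;
\item[(3)] $A$ is the Jacobian algebra of a quiver with potential.
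\end{itemize}
The equivalence of (1) and (3) is due to \cite{KL,Tomonaga}. Our contribution is
their equivalence with (2), and above all the construction of a category from
the algebra.

This rests on a classification which needs no hypothesis on the characteristic
and no Calabi-Yau condition. We show that dg categories with a cluster tilting
object correspond bijectively to triples $(A,I,\eta)$. Here $A$ is Gorenstein of
dimension at most $1$, the bimodule $I$ is a twist of the dual $DA$, and
\[
\eta\in\Ext^4_{A^e}(I,A)
\]
is a class which becomes invertible in the singularity category of bimodules.

We work more generally with $d$-cluster tilting objects such that
$\Hom(T,T[-i])=0$ for $1\leq i\leq t$, where $d\leq 2t+2$. In this range, the
Gorenstein property and the triangulated stable Calabi-Yau property are due to
Beligiannis \cite{Beligiannis}, after \cite{KR2}. The case $t=d-1$ of our
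classification is the derived Auslander--Iyama correspondence of \cite{JM} for
$d\geq 2$. The case of hereditary $A$ contains the recognition theorem of
\cite{KR2}.

The model for the classification comes from topology. Hendriks \cite{Hendriks}
classified $3$-dimensional Poincar\'e complexes by their fundamental triples, and
Turaev \cite{Turaev} determined which triples occur; see \cite{BB,BBH} for higher
dimensions. We carry this strategy over to dg algebras, attaching cells as in
Wall \cite{Wall}.

In section~\ref{s:gor}, we state the classification and construct the triple.
Section~\ref{s:conv} goes back from the triple to the category, and
section~\ref{s:cy} treats the Calabi-Yau structures. In section~\ref{s:ex}, we
show that every algebra occurs when $d>2t+2$, and that the class $\eta$ cannot be
omitted: uncountably many dg cluster categories may share one Jacobian algebra.

Two questions are left open. We do not decide the converse for $d=2$ when only
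the triangulated categories are assumed to be Calabi-Yau. In positive
characteristic, we obtain an equivalence only for exact Calabi-Yau structures.

\section{The Gorenstein property}\label{s:gor}

\subsection{The main result}\label{ss:main}
An ordinary algebra $A$ is always basic and finite-dimensional. Modules are right
modules unless stated otherwise, and $D=\Hom_k(?,k)$. We use homological degrees,
and say that a complex \emph{lies in degrees $\geq a$} if its homology does.
Tensor products over algebras and dg algebras are derived. We write
$\sg(A)=\cd^b(\mod A)/\per A$ for the singularity category. We fix integers
$d\geq 2$ and $0\leq t\leq d-1$ and put
\[
n=d+1,\qquad g=d-1-t.
\]
The inequality $d\leq 2t+2$ is equivalent to each of $n\leq 2t+3$, $g\leq t+1$
and $2g\leq d$.

A \emph{pair of type $(d,t)$} consists of a pretriangulated dg category $\cc$,
whose homotopy category is $\Hom$-finite with split idempotents, and a basic
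object $T$ such that
\begin{itemize}
\item[a)] $T$ is $d$-cluster tilting: an object $X$ is in $\add T$ iff
$\Hom(T,X[i])=0$ for $0<i<d$, and also iff $\Hom(X,T[i])=0$ for $0<i<d$;
\item[b)] $\Hom(T,T[-i])=0$ for $1\leq i\leq t$.
\end{itemize}
Pairs are considered up to quasi-equivalences preserving $T$. The classical case
is $(d,t)=(2,0)$, where condition b) is empty.

A \emph{twisted dual} of $A$ is a bimodule $I$ isomorphic to $DA$ with the action
on one side twisted by an automorphism. If $A$ is Gorenstein, then $I$ is a
two-sided tilting complex with inverse $I^{-1}=\RHom_{A\op}(I,A)$, and tensoring
with $I^{\pm1}$ preserves perfect complexes of bimodules. A \emph{triple of type
$(d,t)$} consists of
\begin{itemize}
\item[a)] an algebra $A$ which is Gorenstein of dimension at most $g$,
\item[b)] a twisted dual $I$ of $A$,
\item[c)] a morphism $\eta:I\to A[d+2]$ of $\cd(A^e)$ which becomes invertible in
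$\sg(A^e)$.
\end{itemize}
An isomorphism of triples is given by compatible isomorphisms of the algebras and
of the bimodules which preserve $\eta$.

\begin{theorem}
Suppose that $d\leq 2t+2$. There is a bijection from the equivalence classes of
pairs of type $(d,t)$ onto the isomorphism classes of triples of type $(d,t)$.
The triple of $(\cc,T)$ has $A=\End(T)$ and $I=\Hom(T,T[d])$.
\end{theorem}

The proof is completed in section~\ref{ss:proofmain}.

\begin{corollary}
\begin{itemize}
\item[a)] An algebra $A$ is the endomorphism algebra of a cluster tilting object
in a $\Hom$-finite algebraic triangulated category with split idempotents iff it
is Gorenstein of dimension at most $1$ and $I\cong A[4]$ in $\sg(A^e)$ for some
twisted dual $I$.
\end{itemize}
Now let $(\cc,T)$ be a pair of type $(d,t)$, where $d\leq 2t+2$.
\begin{itemize}
\item[b)] If $[d]$ is a Serre functor of the homotopy category of $\cc$, then
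$DA\cong A[d+2]$ in $\sg(A^e)$. Hence $\sg(A)$ is $(d+1)$-Calabi-Yau.
\item[c)] If $A$ is selfinjective or of finite global dimension, the pair is
determined by $(A,I)$. In the second case, if $I\cong DA$, then $\cc$ is the
cluster category of the $(d+1)$-Calabi-Yau completion of $A$.
\end{itemize}
\end{corollary}

\begin{proof}
The algebra $A^e$ is Gorenstein of dimension at most $2g<d+2$. So the morphisms
$I\to A[d+2]$ are the same in $\cd(A^e)$ and in $\sg(A^e)$. This gives a). In b),
Serre duality yields $I\cong DA$, and $?\ten_ADA[-1]$ is the Serre functor of
$\sg(A)$, see \cite{AO}.

For c), suppose first that $A$ is selfinjective. Two choices of $\eta$ differ by a
stable automorphism of $I$. On each block, $I$ is either projective or has a
local endomorphism ring with non zero stable quotient. So the stable automorphism
lifts to an automorphism. If $A$ has finite global dimension, then $A^e$ has
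global dimension at most $2g$, and $\eta=0$. The completion
$T_A((DA)^{-1}[d])$ is $(d+1)$-Calabi-Yau \cite{Keller11} and has the same
homology as $A$ in degrees $\leq t$. By proposition~\ref{ss:dict} below, its
cluster category yields a pair of type $(d,t)$, whose triple is $(A,DA,0)$.
\end{proof}

\subsection{Reminder on connective dg algebras}\label{ss:conn}
Let $\Ga$ be a dg algebra concentrated in degrees $\geq0$ such that $A=H_0\Ga$ is
basic and finite-dimensional. We write $\pvd\Ga$ for the category of dg modules
with finite-dimensional total homology, and put $X^*=\RHom_\Ga(X,\Ga)$. We will
use the following standard facts.

If $X$ is bounded below, then $X$ and $X\ten_\Ga A$ have the same lowest non zero
homology. In particular, $?\ten_\Ga A$ detects isomorphisms between such modules.
We refer to this as \emph{Nakayama's lemma}.

A perfect module has \emph{amplitude $[a,b]$} if it belongs to
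$\add\Ga[a]*\cdots*\add\Ga[b]$. This holds iff $X$ lies in degrees $\geq a$ and
$X^*$ in degrees $\geq-b$.

If the simple $A$-modules are perfect over $\Ga$, each $H_i\Ga$ is
finite-dimensional. Indeed, by induction, $\tau_{<i}\Ga$ is perfect, hence so is
$\tau_{\geq i}\Ga$, and its homology in degree $i$ is finitely generated.

We call $\Ga$ \emph{regular} if the simple left and right $A$-modules are perfect
over $\Ga$ and $S^*[n]$ is a simple left $A$-module for each simple right module
$S$. As there are equally many simples on both sides, the condition is
left-right symmetric. The functor $M\mapsto M^*[n]$ is then an exact duality from
$\mod A$ to $\mod A\op$. It is represented by $I=A^*[n]$, which is therefore a
twisted dual. Every $M\in\mod A$ has amplitude $[0,n]$.

\subsection{Reminder on cluster categories}\label{ss:dict}
The next proposition is contained in \cite[Theorems A and B]{Tomonaga}. It builds
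on \cite{Amiot,Guo}; see also \cite{Hanihara}. We recall the argument.

\begin{proposition}
The map $(\cc,T)\mapsto\Ga=\tau_{\geq0}\cc(T,T)$ is a bijection from the
equivalence classes of pairs of type $(d,t)$ onto the quasi-isomorphism classes
of regular dg algebras with $H_i\Ga=0$ for $1\leq i\leq t$. Its inverse takes
$\Ga$ to the idempotent completion of $\per\Ga/\pvd\Ga$, with the object $\Ga$.
Moreover, $A^*[n]\cong\Hom(T,T[d])$ as bimodules.
\end{proposition}

\begin{proof}
Let $E=\cc(T,T)$. Each object $X$ has a resolution of length $d-1$ by right
$\add T$-approximations \cite[5.5]{KR}, so $\cc\simeq\per E$. The functor
$\tau_{\geq0}$ preserves the triangles of this resolution. Hence $\tau_{\geq0}X$
has amplitude $[0,d-1]$ over $\Ga$, and $(\tau_{\geq0}X)\ten_\Ga E\cong X$.

For $M\in\mod A$, choose a triangle $Z\to T_1\to T_0\to Z[1]$ with $T_i\in\add T$
such that $M$ is the cokernel of $H_0T_1\to H_0T_0$. Then $M$ is an iterated
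extension of $\tau_{\geq0}T_0$, $(\tau_{\geq0}T_1)[1]$ and $(\tau_{\geq0}Z)[2]$.
So $M$ has amplitude $[0,n]$ and $M\ten_\Ga E=0$. Therefore $\RHom_\Ga(M,E)=0$
and $M^*\cong\RHom_\Ga(M,E/\Ga)[-1]$. Since $E/\Ga$ lies in degrees $\leq-d$, we
get $M^*[n]\cong\Hom_A(M,H_{-d}E)$. The same argument applies to left modules, so
$\Ga$ is regular. The module $E/\Ga$ is in the localizing subcategory generated
by $\mod A$, and $E$ is right orthogonal to this subcategory. By \cite{Neeman},
$E$ is the dg endomorphism algebra of $\Ga$ in $\per\Ga/\pvd\Ga$.

Conversely, let $\Ga$ be regular, and let $T$ be its image in the quotient. The
space $\Hom(T[i],T)$ is the colimit of the $H_i$ of the cones over the morphisms
$M\to\Ga$ with $M\in\pvd\Ga$. By regularity, each such morphism factors through
$\tau_{\leq-n}M$. Hence $\Hom(T[i],T)=H_i\Ga$ for $i>-d$.

Any object of the quotient is represented by a perfect $X$ lying in degrees
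$\geq0$. Put $N=\tau_{\leq-d}X^*$. Then $N^*$ is in $\pvd\Ga$ and lies in degrees
$\geq-1$. The cone over $N^*\to X$ lies in degrees $\geq0$ and has dual
$\tau_{>-d}X^*$. So it has amplitude $[0,d-1]$. Thus each object of the quotient
is in $\add T*\cdots*\add T[d-1]$. This implies that the quotient is
$\Hom$-finite and that $T$ is $d$-cluster tilting.
\end{proof}

\subsection{The triple of a pair}\label{ss:triple}
Let $\Ga$ be regular with $H_i\Ga=0$ for $1\leq i\leq t$, and put $I=A^*[n]$.
Consider $K=A\ten_\Ga A$ in $\cd(A^e)$. The multiplication $\eps$ yields a
triangle
\begin{equation}\label{eq:K}
K^+\longrightarrow K\stackrel{\eps}{\longrightarrow}A
\stackrel{\delta}{\longrightarrow}K^+[1].
\end{equation}

\begin{proposition}
Suppose that $d\leq 2t+2$.
\begin{itemize}
\item[a)] The algebra $A$ is Gorenstein of dimension at most $g$.
\item[b)] The complex $K$ is perfect over $A^e$, and $K^+\cong I^{-1}[n]$ in
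$\cd(A^e)$.
\end{itemize}
\end{proposition}

\begin{proof}
As a complex of right modules, $K$ has amplitude $[0,n]$ and is the direct sum of
$A$ and $K^+\cong(\tau_{\geq1}\Ga)\ten_\Ga A[1]$. The latter lies in degrees
$\geq t+2$, so it has amplitude $[t+2,n]$. Hence $L=\RHom_A(K^+,A)[n]$ has
amplitude $[0,g]$ as a complex of left modules.

Since $A$ is perfect over $\Ga$, we have in $\cd(A^e)$
\[
\RHom_A(K,A)[n]\cong\RHom_\Ga(A,A)[n]\cong A\ten_\Ga A^*[n]\cong K\ten_AI.
\]
Dualizing \eqref{eq:K} thus gives a triangle $A[n]\to K\ten_AI\to L\to A[n+1]$.
In degrees $\leq t+1$, the complex $K\ten_AI$ has the same homology as $I$. Now
$g\leq t+1$ and $g<n$, and $L$ lies in degrees $0,\ldots,g$. So $L\cong I$ in
$\cd(A^e)$, and $I$ has projective dimension at most $g$ as a left module. The
same argument for $\Ga\op$ completes the proof of a).

By biduality, $K^+\cong\RHom_{A\op}(L,A)[n]=I^{-1}[n]$. Finally, $K$ has
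finite-dimensional total homology, and $S\ten_AK\ten_AS'=S\ten_\Ga S'$ is bounded
for all simple right modules $S$ and simple left modules $S'$. So $K$ is perfect
over $A^e$.
\end{proof}

We put $\eta=I\ten_A\delta:I\to A[d+2]$. Its cone $I\ten_AK[1]$ is perfect, so
$(A,I,\eta)$ is a triple. In the other direction, any triple defines a triangle
\eqref{eq:K} with $\delta=I^{-1}\ten_A\eta$ and with $K$ perfect. We have
$K^+=\tau_{\geq1}K$, and the automorphisms of $I^{-1}$ correspond to those of
$I$. Therefore two triples are isomorphic iff the associated data $(A,K,\eps)$
are isomorphic.

\section{The converse}\label{s:conv}

\subsection{The Hurewicz map}\label{ss:hur}
Let $l\subset A$ be the span of a complete set of primitive orthogonal
idempotents. It is a separable algebra, and the finitely generated projective
$A$-bimodules are the $A\ten_lV\ten_lA$ for finite-dimensional $l$-bimodules $V$.

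A \emph{semi-free} dg algebra is one of the form $\Ga=(T_lV,d)$ with
$V=\bigoplus_{i\geq0}V_i$. We assume that $H_0\Ga=A$. The dg algebra of a pair has
such a model, since the summands of $T$ provide the idempotents. We write
$\Ga^{<m}$ for the dg subalgebra generated by the $V_i$ with $i<m$. The standard
bimodule resolution of $\Ga$ shows that $A\ten_\Ga A$ is represented by the
complex $K(\Ga)$ with components
\[
K(\Ga)_0=A\ten_lA,\qquad K(\Ga)_{i+1}=A\ten_lV_i\ten_lA.
\]
Let $\nabla:\Ga\to A\ten_lV\ten_lA$ be the derivation with
$\nabla v=1\ten v\ten1$. The differential of $K(\Ga)$ takes $\nabla v$ to
$v\ten1-1\ten v$ for $v\in V_0$, and to $-\nabla dv$ for the other generators.
So $\nabla$ induces maps
\[
h:H_i\Ga\longrightarrow H_{i+1}K(\Ga),\qquad i\geq1.
\]

\begin{lemma}
We have $H_0K(\Ga)=A$ and $H_1K(\Ga)=0$. Let $s\geq0$. If $H_i\Ga=0$ for
$1\leq i\leq s$, then $h$ is bijective for $1\leq i\leq 2s+1$ and surjective for
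$i=2s+2$. In particular, $H_i\Ga=0$ for $1\leq i\leq s$ iff $H_iK(\Ga)=0$ for
$1\leq i\leq s+1$.
\end{lemma}

\begin{proof}
Let $J$ be the kernel of $\Ga\to A$. It lies in degrees $\geq s+1$. The triangle
$A\ten_\Ga J\to A\to K(\Ga)$ gives the first assertion, and isomorphisms
$H_{i+1}K(\Ga)\cong H_i(A\ten_\Ga J)$ for $i\geq1$. To compute them, resolve $A$
by the cone over $A\ten_lV\ten_l\Ga\to A\ten_l\Ga$. For a cycle $z$ of positive
degree, the natural lift of $\nabla z$ to this cone has boundary $\pm1\ten z$.
Thus, up to sign, $h$ is induced by $J\to A\ten_\Ga J$. The cocone of this
morphism is $J\ten_\Ga J$, which lies in degrees $\geq 2s+2$. The last assertion
follows by induction on $s$.
\end{proof}

\subsection{Realizing complexes of bimodules}\label{ss:real}

\begin{proposition}
Suppose that $n\leq 2t+3$. Let $K$ be a perfect complex of $A$-bimodules of
amplitude $[0,n]$, and $\eps:K\to A$ a morphism whose cocone lies in degrees
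$\geq t+2$.
\begin{itemize}
\item[a)] There is a semi-free dg algebra $\Ga$ with finitely many generators, all
of degree $<n$, such that $H_0\Ga=A$ and $K(\Ga)\cong K$ over $A$. We have
$H_i\Ga=0$ for $1\leq i\leq t$.
\item[b)] If $\Ga'$ is semi-free with $H_0\Ga'=A$ and $K(\Ga')\cong K$ over $A$,
there is a quasi-isomorphism $\Ga\to\Ga'$.
\end{itemize}
\end{proposition}

\begin{proof}
a) For $2\leq m\leq n$, we construct $\Ga^{<m}$ together with a morphism
$K(\Ga^{<m})\to K$ over $A$ whose cone $Z_m$ lies in degrees $>m$.

A finite presentation of $A$ by a quiver with relations gives a semi-free dg
algebra with generators in degrees $0$ and $1$. Its complex has amplitude $[0,2]$
and the cone over $\eps$ lies in degrees $\geq3$. So the augmentation of this
complex lifts to $K$. We add finitely many generators of degree $1$ with zero
differential so as to make the lift surjective on $H_2$. As $H_1$ vanishes on
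both sides, this settles the case $m=2$.

Let $2\leq m<n$. Choose a projective cover $P=A\ten_lV_m\ten_lA$ of
$H_{m+1}Z_m$. It determines morphisms $P[m+1]\to Z_m$ and
$P[m]\to K(\Ga^{<m})$. The complexes $K(\Ga^{<m})$ and $K$ have the same homology
in degrees $<m$. So lemma~\ref{ss:hur} applies to $\Ga^{<m}$ with
$s=\min(t,m-2)$. Since $m-1\leq 2s+2$, the map
$h:H_{m-1}\Ga^{<m}\to H_mK(\Ga^{<m})$ is onto. We can therefore lift
$V_m\to H_mK(\Ga^{<m})$ to the cycles of degree $m-1$ of $\Ga^{<m}$. We use this
lift, up to sign, as the differential on $V_m$. Then $K(\Ga^{<m+1})$ is the cone
over $P[m]\to K(\Ga^{<m})$. By the octahedral axiom, the morphism to $K$ extends
to it in such a way that $Z_{m+1}$ is the cone over $P[m+1]\to Z_m$. This cone
lies in degrees $>m+1$.

Finally, $Z_{n-1}$ has amplitude $[0,n]$ and lies in degrees $\geq n$. So it is a
shifted projective bimodule, and $Z_n=0$. We take $\Ga=\Ga^{<n}$. The vanishing of
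$H_i\Ga$ follows from lemma~\ref{ss:hur}.

b) By the same lemma, $H_i\Ga'=0$ for $1\leq i\leq t$. Represent the isomorphism
$K(\Ga)\to K(\Ga')$ by a chain map $\phi$. We will construct $f:\Ga\to\Ga'$ with
$K(f)=\phi$. On $V_0$, let $f$ be any lift of the map to $A$. Since
$H_0K(\Ga')=A$ and $H_1K(\Ga')=0$, we may change $\phi$ by a homotopy so that it
agrees with $K(f)$ in degrees $0$ and $1$. Suppose that $f$ is defined on
$\Ga^{<m}$, where $1\leq m<n$. For $v$ in a basis of $V_m$ adapted to the
idempotents, we need $y\in\Ga'_m$ with
\[
dy=f(dv),\qquad \nabla y=\phi(\nabla v).
\]

If $m=1$, choose $y$ satisfying the first equation. Then
$\phi(\nabla v)-\nabla y$ is a $2$-cycle of $K(\Ga')$, that is, an element of
$H_2K(\Ga'^{<2})$. By the lemma, it equals $\nabla z$ for a cycle $z$ of degree
$1$. We replace $y$ by $y+z$.

If $m\geq2$, choose $y$ satisfying the second equation. Then $z=f(dv)-dy$ is a
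cycle of degree $m-1$ in $\Ga'^{<m}$, and $\nabla z=0$ because $\phi$ is a chain
map. The lemma applies to $\Ga'^{<m}$ with $s=\min(t,m-2)$, and $m-1\leq 2s+1$
because $m\leq 2t+2$. So $z=dy'$ for some $y'\in\Ga'^{<m}$ of degree $m$. We have
$\nabla y'=0$, since $\Ga'^{<m}$ has no generators of degree $m$. We replace $y$
by $y+y'$.

This defines $f$. The canonical morphism $A\ten_\Ga\Ga'\to A$ becomes the
isomorphism $K(f)$ under $?\ten_{\Ga'}A$. By Nakayama's lemma over $\Ga'$, it is
invertible. Hence $A\ten_\Ga f$ is invertible, and so is $f$, by Nakayama's lemma
over $\Ga$.
\end{proof}

\subsection{Regularity}\label{ss:reg}

\begin{proposition}
Suppose that $d\leq 2t+2$. Let $(A,I,\eta)$ be a triple of type $(d,t)$ and
$\eps:K\to A$ the associated morphism. Then proposition~\ref{ss:real} applies to
$\eps$, and the resulting dg algebra $\Ga$ is regular.
\end{proposition}

\begin{proof}
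The complex $K^+=I^{-1}[n]$ lies in degrees $\geq n-g=t+2$. Let $S$ be a simple
right module, and put $U=\RHom_A(S,A)$ and $S'=\Hom_A(S,I)$. The left module $S'$
is simple, and $U[n]$ lies in degrees $\geq2$. We tensor \eqref{eq:K} with $S$ and
dualize, using $\RHom_A(S\ten_AI^{-1},A)\cong S'$. This gives a triangle
\begin{equation}\label{eq:S}
U[n]\stackrel{j}{\longrightarrow}\RHom_A(S\ten_AK,A)[n]\longrightarrow S'
\longrightarrow U[n+1].
\end{equation}
So $S\ten_AK$ has amplitude $[0,n]$ for each $S$. Hence $K$ has amplitude $[0,n]$
over $A^e$, and $\Ga$ exists. It is homologically smooth, so all simple modules
are perfect over $\Ga$.

The middle term of \eqref{eq:S} is now $A\ten_\Ga S^*[n]$. By Nakayama's lemma,
$S^*[n]$ lies in degrees $\geq0$ and its $H_0$ is $S'$. We have to show that the
truncation morphism $\phi:S^*[n]\to S'$ is invertible, or equivalently, that
\[
A\ten_\Ga\phi:A\ten_\Ga S^*[n]\longrightarrow K\ten_AS'
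\]
is invertible. It induces an isomorphism in $H_0$. The truncation $\tau_{\geq1}$
of its source is $U[n]$. That of its target is
\[
I^{-1}[n]\ten_A\RHom_A(S,I)\cong\RHom_A(S,A)[n]=U[n].
\]
So $A\ten_\Ga\phi$ induces an endomorphism $\chi$ of $U[n]$. Since $A$ is
Gorenstein, $\RHom_A(?,A)$ is a duality of bounded derived categories, and
$\End(U)=k$. It thus suffices to show that $\chi\neq0$, that is,
$(A\ten_\Ga\phi)\circ j\neq0$. The $A$-dual of this composition is
\[
S'^*\ten_\Ga A\xrightarrow{\ \phi^*\ten A\ }S[-n]\ten_\Ga A\longrightarrow S[-n].
\]
Under adjunction, it corresponds to $\phi^*:S'^*\to S[-n]$. This morphism is non
zero because $\phi$ is non zero and $(?)^*$ is a duality on perfect modules.
\end{proof}

\subsection{Proof of the main result}\label{ss:proofmain}
Propositions~\ref{ss:dict} and \ref{ss:triple} define the map from pairs to
triples. It is surjective by proposition~\ref{ss:reg}. Suppose that two pairs
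have isomorphic triples. Complete sets of primitive orthogonal idempotents are
conjugate, and inner automorphisms of $A$ extend to automorphisms of the triple.
So we may choose semi-free models $\Ga'$ and $\Ga''$ for the two pairs with the
same $A$ and $l$, and with $K(\Ga')\cong K(\Ga'')$ over $A$. By
proposition~\ref{ss:real} b), both receive quasi-isomorphisms from the same dg
algebra $\Ga$. By proposition~\ref{ss:dict}, the pairs are equivalent. \qed

\section{The Calabi-Yau property}\label{s:cy}

\subsection{Reminder on Calabi-Yau structures}\label{ss:remcy}
Let $\mathcal A$ be a pretriangulated dg category whose homotopy category is
$\Hom$-finite. A class in the dual cyclic homology $DHC_{-m}(\mathcal A)$ defines
trace forms on the spaces $\Hom(X,X[m])$. It is a \emph{right $m$-Calabi-Yau
structure} if the resulting pairings
$\Hom(X,Y)\times\Hom(Y,X[m])\to k$ are perfect.

Let $\Ga$ be homologically smooth and $\Ga^!=\RHom_{\Ga^e}(\Ga,\Ga^e)$. We write
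$B$ for Connes' operator. An \emph{exact left $n$-Calabi-Yau structure} on $\Ga$
is a class $w\in HC_{n-1}(\Ga)$ such that
\[
Bw\in HH_n(\Ga)=\Hom_{\cd(\Ga^e)}(\Ga^![n],\Ga)
\]
is invertible. We will use the following results.
\begin{itemize}
\item[(1)] Such a structure induces a right $n$-Calabi-Yau structure on
$\pvd\Ga$, see \cite[Theorem 3.1]{BD}.
\item[(2)] If $\Ga$ is the regular dg algebra of a pair $(\cc,T)$, the right
$(d+1)$-Calabi-Yau structures on $\pvd\Ga$ correspond bijectively to the right
$d$-Calabi-Yau structures on $\cc$, see \cite[Theorem C]{Tomonaga}.
\item[(3)] In characteristic zero, the algebras $\End(T)$ for the pairs of type
$(2,0)$ with a right $2$-Calabi-Yau structure are the finite-dimensional
(completed) Jacobian algebras of quivers with potential, see
\cite[Theorem B]{KL} and \cite[Theorem D]{Tomonaga}.
\end{itemize}

Let $\mu\in HH_n(A)$ and $X,Y\in\mod A$. The image of $\mu$ in
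\[
HH_n(A,\End_kX)=\Tor_n^A(X,DX)=D\Ext^n_A(X,X)
\]
is a linear form $\tr_X$. Up to sign, the pairing $(f,f')\mapsto\tr_X(ff')$
corresponds to the cap product with $\mu$,
\begin{equation}\label{eq:cap}
\begin{split}
\Ext^i_A(Y,X)&=HH^i(A,\Hom_k(Y,X))\\
&\longrightarrow HH_{n-i}(A,\Hom_k(Y,X))=D\Ext^{n-i}_A(X,Y).
\end{split}
\end{equation}
The same formulas hold over $\Ga$. For Gorenstein $A$, we call $\mu$ \emph{stably
nondegenerate} if \eqref{eq:cap} is bijective for all Cohen-Macaulay modules
$X,Y$ and all $0<i<n$. Recall that each object of $\sg(A)$ is isomorphic to a
Cohen-Macaulay module, and that for such modules, the groups $\Ext^i$ with $i>0$
are the same in $\mod A$ and in $\sg(A)$.

\subsection{Calabi-Yau tilted algebras}\label{ss:cythm}

\begin{theorem}
Suppose that $d\leq 2t+2$. Consider the following conditions on an algebra $A$.
\begin{itemize}
\item[a)] $A\cong\End(T)$ for a pair $(\cc,T)$ of type $(d,t)$ such that $\cc$ has
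a right $d$-Calabi-Yau structure.
\item[b)] $A$ is Gorenstein of dimension at most $d-1-t$, and its dg singularity
category has a right $(d+1)$-Calabi-Yau structure.
\item[c)] $A$ is Gorenstein of dimension at most $d-1-t$, and there is
$w\in HC_d(A)$ such that $Bw$ is stably nondegenerate.
\item[d)] $A\cong H_0\Ga$ for a smooth connective dg algebra $\Ga$ which has an
exact left $(d+1)$-Calabi-Yau structure and satisfies $H_i\Ga=0$ for
$1\leq i\leq t$.
\end{itemize}
In any characteristic, we have
{\rm c)} $\Leftrightarrow$ {\rm d)} $\Rightarrow$ {\rm a)} $\Rightarrow$ {\rm b)}.
In characteristic zero, the four conditions are equivalent.
\end{theorem}

We prove the theorem in section~\ref{ss:proofcy}, after four lemmas. Taking
$(d,t)=(2,0)$ and using fact (3), we obtain the following.

\begin{corollary}
In characteristic zero, an algebra is Jacobian iff it is Gorenstein of dimension
at most $1$ and its dg singularity category has a right $3$-Calabi-Yau structure.
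\end{corollary}

\subsection{Extensions of Cohen-Macaulay modules}\label{ss:ext}

\begin{lemma}
Let $\Ga$ be as in proposition~\ref{ss:triple}, and let $X,Y\in\mod A$ with $X$
Cohen-Macaulay. Then $\Ext^i_A(Y,X)\to\Ext^i_\Ga(Y,X)$ is bijective for $i<n$.
\end{lemma}

\begin{proof}
We have $\Ext^i_\Ga(Y,X)=\Hom(Y\ten_AK,X[i])$. The complex $X\ten_AI$ is a module,
since $X$ is Cohen-Macaulay. Therefore
\begin{equation}\label{eq:van}
\Hom(Y\ten_AI^{-1}[j],X[i])=\Hom(Y,X\ten_AI[i-j])=0\quad\text{for }i<j.
\end{equation}
Now apply $\Hom(Y\ten_A?,X[i])$ to the triangle \eqref{eq:K}.
\end{proof}

\subsection{Traces on the derived category}\label{ss:koszul}
The following is a form of Koszul duality for cyclic homology; compare
\cite{VdB} and \cite[Proposition 4.4.1]{KL}. Let $\cd$ be the dg enhancement of
$\cd^b(\mod A)$.

\begin{lemma}
There is an isomorphism $HC^-_n(A)\cong DHC_{-n}(\cd)$. Up to sign, it takes a
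class with underlying Hochschild class $\mu$ to a class whose traces on modules
are the forms $\tr_X$ of $\mu$.
\end{lemma}

\begin{proof}
The complex underlying an object of $\cd$ has finite-dimensional homology and
carries an action of $A$. This defines a dg functor from $A\op\ten\cd$ to
$\per k$, and hence a pairing between the mixed complexes of $A$ and of $\cd$. It
suffices to show that the pairing is perfect on Hochschild homology.

For $N\in\cd^b(\mod A^e)$, let $N^\natural$ be the $\cd$-bimodule
$(X,Y)\mapsto\RHom_A(X\ten_AN,Y)$. Evaluation defines a pairing between
$HH_*(A,N)$ and $HH_{-*}(\cd,N^\natural)$. It is natural in $N$ and compatible
with triangles, and for $N=A$ it is the above pairing. By d\'evissage, we may
assume that $N=\Hom_k(Y_0,X_0)$ for modules $X_0$ and $Y_0$. Then
$N^\natural(X,Y)\cong\cd(X,Y_0)\ten\cd(X_0,Y)$ is representable. The two spaces
become $\Tor^A_*(X_0,DY_0)$ and $\Ext^*_A(X_0,Y_0)$ with their canonical pairing,
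which is perfect. The claim on traces follows from naturality with respect to
$A\to\End_kX$.
\end{proof}

\subsection{Nondegenerate classes}\label{ss:nondeg}
Let $A$ be Gorenstein of dimension at most $g$. Put $L^\vee=\RHom_{A^e}(L,A^e)$
for $L\in\cd^b(\mod A^e)$. Thus $A^\vee\cong(DA)^{-1}$ lies in degrees
$-g,\ldots,0$. We write $\sHom$ for the morphisms in $\sg(A^e)$. Since $A^e$ is
Gorenstein, there is an exact sequence, natural in $N\in\cd^b(\mod A^e)$,
\begin{equation}\label{eq:tate}
\begin{split}
H_0(N\ten_{A^e}L^\vee)\to\Hom(L,N)&\to\sHom(L,N)\\
&\stackrel{\partial}{\to}H_{-1}(N\ten_{A^e}L^\vee)\to\Hom(L,N[1]).
\end{split}
\end{equation}
This is the norm sequence of \cite{Buchweitz}. It arises because the cone over the
map from a resolution of $L$ to the dual of a resolution of $L^\vee$ is a complete
resolution. For $L=A^\vee[n+1]$, we get
\[
\partial:\sHom(A^\vee[n+1],N)\longrightarrow HH_n(A,N).
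\]
This map is bijective for $N=A$, since $A^\vee[n]$ lies in degrees $>0$.

\begin{lemma}
If $\mu\in HH_n(A)$ is stably nondegenerate, then
$u=\partial^{-1}\mu:A^\vee[n+1]\to A$ is invertible in $\sg(A^e)$.
\end{lemma}

\begin{proof}
Let $X,Y$ be Cohen-Macaulay, $N=\Hom_k(Y,X)$ and $0<i<n$. The complex
$N\ten_{A^e}A^\vee\cong X\ten_A\RHom_A(Y,A)$ lies in degrees $\geq0$. So by
\eqref{eq:tate}, we have $\sHom(A,N[i])=\Ext^i_A(Y,X)$. By \eqref{eq:van} for
$I=DA$, the map $\partial$ is bijective for the coefficients $N[i]$. By
naturality of $\partial$, these identifications turn $\sHom(u,N[i])$ into the cap
product \eqref{eq:cap}, up to sign. So it is bijective for $i=1,2$.

Let $Z$ be a Cohen-Macaulay bimodule isomorphic to the cocone of $u$. We have just
shown that $\Ext^1_{A^e}(Z,\Hom_k(Y,X))=0$ for all Cohen-Macaulay $X$ and $Y$. As
left modules, $A$ and $A^\vee$ are perfect. So $Z$ and its cosyzygies are both
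Cohen-Macaulay and perfect as left modules, hence projective as left modules. It
follows that, for every module $Y$, the module $Y\ten_AZ$ is an arbitrarily high
syzygy, hence Cohen-Macaulay, and that
\[
\Ext^1_{A^e}(Z,\Hom_k(Y,X))=\Ext^1_A(Y\ten_AZ,X).
\]
If $Y$ is Cohen-Macaulay, we take for $X$ a syzygy of $Y\ten_AZ$ and find that
$Y\ten_AZ$ is projective. An arbitrary $Y$ has a finite resolution by
Cohen-Macaulay modules. So $Y\ten_AZ$ is of finite projective dimension, and
therefore projective. Thus $\Ext^1_{A^e}(Z,?)$ vanishes on the simple bimodules,
and $Z$ is projective.
\end{proof}

\subsection{Lifting cyclic classes}\label{ss:lift}
The next lemma expresses the familiar principle that relative cyclic homology is
Hochschild homology in a stable range. We need the precise range.

\begin{lemma}
Let $\Ga=T_lV$ be semi-free with $H_0\Ga=A$ and $H_i\Ga=0$ for $1\leq i\leq t$,
and let $n\leq 2t+3$. Suppose that $w\in HC_{n-1}(A)$ and $c\in HH_n(\Ga,A)$ are
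such that $Bw$ is the image of $c$ in $HH_n(A)$. Then there is
$w'\in HC_{n-1}(\Ga)$ lifting $w$ such that $Bw'$ has image $c$.
\end{lemma}

\begin{proof}
By adjoining generators $W$ of degrees $\geq t+2$, we extend $\Ga$ to a semi-free
resolution $R=T_l(V\oplus W)$ of $A$. For an $l$-bimodule $M$, put $M_l=M/[l,M]$.
The cyclic homology of $R$ is computed by the total complex of
\[
\cdots\stackrel{b}{\longrightarrow}R_l\stackrel{B}{\longrightarrow}
(R\ten_l(V\oplus W))_l\stackrel{b}{\longrightarrow}R_l ,
\]
and similarly for $\Ga$, see \cite{CQ}. On words of a given positive length, $b$
is $1-\tau$ and $B$ is the norm, where $\tau$ is the signed cyclic rotation. Let
$Q$ be the quotient of the total complex for $R$ by the one for $\Ga$.

The Hochschild complex of $R$ with coefficients in $A$ is computed by
$A_l\oplus(A\ten_l(V\oplus W))_l[1]$. Its quotient by the corresponding complex
for $\Ga$ is $N[1]$, where $N=(A\ten_lW)_l$. The operator $B$, followed by the
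change of coefficients, yields a diagram with exact rows, commutative up to sign,
\[
\xymatrix@C=0.6cm{
H_nQ\ar[r]\ar[d]&HC_{n-1}(\Ga)\ar[r]\ar[d]&HC_{n-1}(A)\ar[r]\ar[d]&H_{n-1}Q\ar[d]\\
H_nN\ar[r]&HH_n(\Ga,A)\ar[r]&HH_n(A)\ar[r]&H_{n-1}N.}
\]
By a diagram chase, it suffices to show that the left vertical map is surjective
and the right one injective.

The map $Q\to N$ is the composition of surjections $Q\to Q'\to N$, where
$Q'=R/([R,R]+\Ga)$. In internal degrees $\leq 2t+3$, a word which is not in $\Ga$
contains exactly one letter from $W$. Rotation acts freely on such words. So in
these internal degrees, the rows of $Q$ are resolutions of $Q'$. Hence the kernel
of $Q\to Q'$ lies in degrees $\geq 2t+4$.

In degrees $\leq 2t+3$, the complex $Q'$ equals $(\Ga\ten_lW)_l$. So there, the
kernel of $Q'\to N$ equals $(J\ten_lW)_l$, where $J=\ker(\Ga\to A)$ lies in
degrees $\geq t+1$. Filtering by the degree of the letter from $W$, we see that
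this kernel has no homology in degrees $\leq 2t+2$. Since $n-1\leq 2t+2$, the
kernel of $Q\to N$ has no homology in degree $n-1$. This gives both claims.
\end{proof}

\subsection{Proof of the theorem}\label{ss:proofcy}
\emph{d) implies a) and c).} For a simple module $S$, we have
$S^*[n]\cong\Ga^![n]\ten_\Ga DS\cong DS$. So $\Ga$ is regular, and a) follows from
proposition~\ref{ss:dict} and facts (1) and (2). By proposition~\ref{ss:triple},
the algebra $A$ is Gorenstein of dimension at most $g$. Let $w\in HC_d(A)$ be the
image of the given structure. The pairings defined by $Bw$ are restrictions of the
perfect pairings over $\Ga$. By lemma~\ref{ss:ext}, the class $Bw$ is stably
nondegenerate.

\emph{a) implies b).} Again, the Gorenstein property holds by
proposition~\ref{ss:triple}. By fact (2), the category $\pvd\Ga$ has a right
$n$-Calabi-Yau structure. We pull it back along the restriction functor
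$\cd\to\pvd\Ga$. Since $A$ has no cyclic homology in negative degrees, the
localization sequence of \cite{Keller99} shows that $\cd$ and the dg singularity
category have the same $HC_{-n}$. So our class descends to the dg singularity
category. By lemma~\ref{ss:ext}, it gives perfect pairings between $\Ext^1(X,Y)$
and $\Ext^{n-1}(Y,X)$ for all Cohen-Macaulay $X$ and $Y$. Thus it is a right
$n$-Calabi-Yau structure.

\emph{b) implies c) in characteristic zero.} We pull the structure back to $\cd$.
By lemma~\ref{ss:koszul}, we obtain a class in $HC^-_n(A)$ whose underlying
Hochschild class $\mu$ is stably nondegenerate. By Goodwillie's theorem
\cite{Goodwillie}, we have $HP_n(A)\cong HP_n(A/\rad A)$. As
$HC^-_n(A/\rad A)=0$, the map $HC^-_n(A)\to HP_n(A)$ vanishes. Hence
$B:HC_{n-1}(A)\to HC^-_n(A)$ is onto, and $\mu=Bw$ for some $w$.

\emph{c) implies d).} We may assume that $A$ is connected. Put $\mu=Bw$ and
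$u=\partial^{-1}\mu$. By lemma~\ref{ss:nondeg}, the morphism $u$ is invertible.
The complex $A^\vee[n+1]\ten_{A^e}A^\vee$ lies in degrees $\geq n+1-2g>0$. So by
\eqref{eq:tate}, the inverse of $u$ comes from a morphism
$\delta:A\to A^\vee[n+1]$ of $\cd(A^e)$. Then $(A,DA,DA\ten_A\delta)$ is a triple.
Let $K$ and $\Ga$ be as in proposition~\ref{ss:reg}. We have
\[
\delta_*\mu=\partial(\delta u)=\partial(\mathbf 1)=0,
\]
since the identity comes from $\cd(A^e)$. Hence $\mu=\eps_*c$ for some
$c\in HH_n(A,K)=HH_n(\Ga,A)$.

Dualizing \eqref{eq:K} shows that $K^\vee[n]$ lies in degrees $\geq0$ and has
$H_0$ isomorphic to $A$. So for $A$-bimodules $N$, we have naturally
\[
HH_n(\Ga,N)=\Hom_{\cd(A^e)}(K^\vee[n],N)\cong\Hom_{A^e}(A,N).
\]
Thus $c$ is an element of the centre of $A$, which is a local ring. We claim that
$c$ can be chosen invertible. Otherwise $c$ is nilpotent. The equation
$\mu=c\,\eps_*(1)$ shows that the isomorphism $u$ factors through the nilpotent
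endomorphism $c$ of $A$. So $A$ vanishes in $\sg(A^e)$. Then $HH_n(A)=0$, and we
may take $c=1$ after all.

By lemma~\ref{ss:lift}, there is $w'\in HC_d(\Ga)$ such that $\xi=Bw'$ has image
$c$. For a simple module $S$, the morphism
\[
\xi\ten_\Ga DS:S^*[n]\longrightarrow DS
\]
corresponds to the image of $c$ in $HH_n(\Ga,\End_kS)=\Hom_{A^e}(A,\End_kS)$. This
image is non zero because $c$ is invertible. Since $\Ga$ is regular, $S^*[n]$ is
simple, so the morphism is invertible. Thus the cone over $\xi:\Ga^![n]\to\Ga$ is
bounded below and is annihilated by $?\ten_\Ga A/\rad A$. It vanishes by
Nakayama's lemma, and $w'$ is an exact left Calabi-Yau structure. \qed

\section{Counterexamples}\label{s:ex}

\subsection{The bound on $d$ is optimal}
For $t=0$, the following is a theorem of Ladkani \cite{Ladkani}. Together with
theorem~\ref{ss:main}, it determines the algebras $\End(T)$ for every type
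$(d,t)$.

\begin{proposition}
If $d\geq 2t+3$, every algebra $A$ is of the form $\End(T)$ for a pair $(\cc,T)$
of type $(d,t)$ whose homotopy category is $d$-Calabi-Yau.
\end{proposition}

\begin{proof}
Apply the construction in the proof of proposition~\ref{ss:real} a) to $K=A$, and
stop at $m=t+2$. These steps use neither the amplitude of $K$ nor the bound on
$n$. We obtain a semi-free dg algebra $\Lambda$ with finitely many generators, of
degrees $\leq t+1$, such that $H_0\Lambda=A$ and $H_i\Lambda=0$ for
$1\leq i\leq t$. As a bimodule, $\Lambda$ has amplitude $[0,t+2]$. So
$\Lambda^![d]$ lies in degrees $\geq d-t-2\geq t+1$. Therefore the completion
$\Ga=T_\Lambda(\Lambda^![d])$ has the same homology as $\Lambda$ in degrees
$\leq t$. It is smooth and $(d+1)$-Calabi-Yau \cite[Theorem 4.8]{Keller11}, hence
regular. Its cluster category is $d$-Calabi-Yau \cite{Guo}, and we conclude by
proposition~\ref{ss:dict}.
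\end{proof}

\subsection{The class $\eta$ is needed}
Let $k=\mathbb C$, and let $Q$ be the quiver with two vertices, two loops
$x_i,y_i$ at the vertex $i$, and one arrow $c:1\to2$. For $\lambda\in k^\times$,
consider the potential
\[
\Phi(x_1,y_1)+\lambda\,\Phi(x_2,y_2),\qquad
\Phi(x,y)=\tfrac13(x^3+y^3)-\tfrac12(xy)^2 .
\]
Its Jacobian algebra $A$ does not depend on $\lambda$. The quotient of $A$ at each
vertex is
\[
A_0=k\langle\!\langle x,y\rangle\!\rangle/\overline{(x^2-yxy,\ y^2-xyx)}.
\]
In $A_0$, we have $x^2y=y(x^2y)x$, so $x^2y=0$. It follows, using the symmetries
of the relations, that all paths of length $5$ vanish. Hence $A_0$ and $A$ are
finite-dimensional. Let $\Ga_\lambda$ be the completed Ginzburg dg algebra. It is
regular \cite{KY}. Let $\cc_\lambda$ be its dg cluster category. The triple of
$\Ga_\lambda$ has the form $(A,DA,\eta_\lambda)$.

\begin{proposition}
The categories $\cc_\lambda$ fall into uncountably many quasi-equivalence classes.
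\end{proposition}

\begin{proof}
We first look at $\Aut(A_0)$. The space $\rad^2/\rad^3$ has the basis $xy,yx$, and
$\rad^3/\rad^4$ has the basis $xyx,yxy$. Since $x^2$ and $y^2$ are in $\rad^3$,
an automorphism acts on $\rad/\rad^2$ by a monomial matrix. Suppose that this
matrix is $\operatorname{diag}(a,b)$. Comparing the coefficients of $yxy$ in the
image of the first relation gives $a=b^2$. Likewise $b=a^2$. So $\Aut(A_0)$ is an
extension of a finite group by a unipotent group, and its algebraic characters
have finite image.

Let $\Ga_0$ be the completed Ginzburg dg algebra of $\Phi$ and $S$ its simple
module. The algebra $A_0$ is local and Gorenstein, hence selfinjective. The
triangle \eqref{eq:K} gives an exact sequence
\[
0\to\Ext^3_{A_0}(S,S)\to\Ext^3_{\Ga_0}(S,S)\to\Hom(S,S)\to\Ext^4_{A_0}(S,S).
\]
The last map is injective, since $S\ten\eta$ is invertible in $\sg(A_0)$ and $S$
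is not perfect. So $L=\Ext^3_{A_0}(S,S)$ is a line, isomorphic to
$\Ext^3_{\Ga_0}(S,S)$. The group $\Aut(A_0)$ acts on $L$ through a finite subgroup
$G\subset k^\times$.

In $\Ga_\lambda$, we rescale $x_2^*$, $y_2^*$ and the degree $2$ loop at the
vertex $2$ by $\lambda^{-1}$. Then the quotient at each vertex is $\Ga_0$, and
$\lambda$ appears only in the coefficient $\pm\lambda^{-1}$ with which the product
of $c$ and $c^*$ occurs in the differential of this loop. Restriction identifies
both lines $\Ext^3_{\Ga_\lambda}(S_i,S_i)$ with $L$. The two directions between
$S_1$ and $S_2$ carry one-dimensional extension groups, generated by the classes
$\alpha$ and $\beta$ dual to $c$ and $c^*$. The Yoneda product is dual to the
quadratic part of the differential. So $\alpha\beta$ and $\beta\alpha$ are non
zero elements of $L$, and their ratio is $\pm\lambda^{\pm1}$, with signs
independent of $\lambda$. This ratio does not depend on the scaling of $\alpha$
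and $\beta$.

A quasi-isomorphism between $\Ga_\lambda$ and $\Ga_{\lambda'}$ induces an
automorphism of $A$, which must fix both vertices. It therefore acts on each copy
of $L$ by an element of $G$, and $\lambda/\lambda'\in G$. So there are uncountably
many inequivalent pairs $(\cc_\lambda,\Ga_\lambda)$. Each $\cc_\lambda$ has only
countably many cluster tilting objects up to isomorphism, since rigid objects are
determined by their indices \cite{DK}. The claim follows.
\end{proof}

\subsection{Functorial duality is not enough}
Let $d\geq3$ be odd, let the characteristic be different from $2$, and put
$A=k[x]/(x^2)$. The category $\sg(A)$ is $\mod k$ with trivial shift. So it has
functorial isomorphisms $D\Hom(X,Y)\cong\Hom(Y,X[d+1])$. However, the $(d+2)$-th
bimodule syzygy of $A$ is its twist by $x\mapsto-x$, which is not stably
isomorphic to $A\cong DA$. By corollary~\ref{ss:main} b), the algebra $A$ does not
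come from a $d$-Calabi-Yau pair of type $(d,t)$ with $d\leq 2t+2$. Thus, for odd
$d$, the Calabi-Yau structure in condition b) of theorem~\ref{ss:cythm} cannot be
replaced by such isomorphisms.

\end{document}
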